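\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{question}[lemma]{Question}
\newtheorem{claim}{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Stability of strong minimality]{On the stability of strongly minimal algebraic vector fields}
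\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C45, 12H05, 34M45, 32M25}

\begin{document}

\begin{abstract}
Polynomial vector fields of degree $d\geq2$ in dimension $n\geq2$ are shown to be strongly minimal and geometrically trivial outside a single real algebraic hypersurface of the parameter space. The same holds for vector fields with a pole of order at most $d$ along a hyperplane section of a smooth projective variety of degree $\delta$, as soon as $d\geq\max(1,\delta-1)$. This bound is optimal. In both cases all algebraic relations between solutions are determined.

One ingredient is that an algebraic vector field with a zero is strongly minimal if and only if it has no proper invariant subvariety of positive dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The model theory of differentially closed fields predicts that the solutions of a typical nonlinear differential equation satisfy essentially no algebraic relations. Jaoui \cite{Jao23} confirmed much of this prediction for autonomous systems with algebraically independent coefficients. That hypothesis excludes all systems defined over number fields and is destroyed by arbitrarily small perturbations. We replace it with a single real polynomial inequation.

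\subsection{The model-theoretic setting}
Consider a family of algebraic vector fields on a smooth irreducible complex variety of dimension $n\geq2$. Solutions are taken in differential fields whose constants contain $\C$. Two properties of the family are at stake.
\begin{enumerate}
\item \emph{Strong minimality}: $\trdeg(F(y)/F)\in\{0,n\}$ for every solution $y$ of a member of the family and every differential field $F\supset\C$.
\item \emph{Geometric triviality}: if $y_1,\dots,y_r$, with $r\geq2$, are solutions of members of the family and $\trdeg(F(y_1,\dots,y_r)/F)<rn$, then $\trdeg(F(y_i,y_j)/F)\leq n$ for some $i\neq j$.
\end{enumerate}
Once they hold, it remains to find the relations between pairs of solutions.

\subsection{State of the art}
Let $\Xi(n,d)$ be the space of polynomial vector fields of degree at most $d$ on $\A^n$. For a hyperplane section $H_X$ of a smooth projective variety $X$, put $X_0=X\setminus H_X$ and let $\Xi(X_0,d)=H^0(X,\Theta_X(dH_X))$ be the space of vector fields on $X_0$ with a pole of order at most $d$ along $H_X$.

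After the planar case \cite{Jao21}, and the non-autonomous theorem of DeVilbiss and Freitag \cite{DF}, Jaoui \cite[Theorems A and B]{Jao23} proved (1) and (2) outside a \emph{countable union} of proper subvarieties of $\Xi(n,d)$, for $n,d\geq2$. He did the same for $\Xi(X_0,d)$, with $H_X$ smooth and $d$ larger than an unspecified constant. He left open the relations between pairs of solutions, and the existence of examples over $\overline\Q$ for $n\geq4$. Relations between pairs are known for special families, such as the Lotka--Volterra systems \cite{DEJ}.

On the side of foliations by curves, an open dense set of those of degree at least two on $\P^n$ has no invariant \emph{curve}, by Lins Neto \cite{Lin} and Lins Neto--Soares \cite{LS}. Invariant subvarieties of all dimensions were excluded on a dense set for $\P^3$ by Soares \cite{Soa}, on a nonempty open set for $\P^n$ by Loray and Rebelo \cite{LR}, and outside a countable union of subvarieties, for large twists on any projective manifold, by Coutinho and Pereira \cite{CP}.

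\subsection{Statement of the main results}
A subset of a finite-dimensional complex vector space is \emph{negligible} if it lies in the zero set of a nonzero polynomial on the underlying real vector space.

\begin{thmx}\label{A}
Let $n,d\geq2$. Outside a negligible set, the family $\Xi(n,d)$ satisfies (1), (2) and:
\begin{itemize}
\item[(3)] if $y_1,\dots,y_r$ are nonconstant solutions of $v_1,\dots,v_r$, then
$$\trdeg(\C(y_1,\dots,y_r)/\C)=rn$$
unless $y_j=\phi(y_i)$ for some $i\neq j$ and some affine automorphism $\phi$ carrying $v_i$ to $v_j$. If $v_i=v_j$, the only such $\phi$ is the identity.
\end{itemize}
\end{thmx}

So these properties hold on an open dense set, and for all but a proportion $O(1/h)$ of the systems whose coefficients are Gaussian integers of modulus at most $h$. All systems with algebraically independent coefficients are conjugate under $\mathrm{Aut}(\C)$, so they have these properties as well.

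\begin{thmx}\label{B}
Let $X\subset\P^N$ be smooth and irreducible, of dimension $n\geq2$ and degree $\delta$, and let $H_X$ be any hyperplane section. If
$$d\geq\max(1,\delta-1),$$
then outside a negligible set the family $\Xi(X_0,d)$ satisfies (1), (2) and (3), where $\phi$ is now an automorphism of $X$ preserving $X_0$. For every $\delta$, this bound on $d$ is optimal.
\end{thmx}

Property (3) answers, for both families, the question on multidimensionality and internal structure in \cite[\S1.5]{Jao23}.

The minimality criterion of \cite[Theorem C]{Jao23} requires a zero whose eigenvalues are $\Q$-linearly independent (for $n\geq4$), and a zero locus of codimension at least two. The first condition is not open. We remove both. Call a closed subvariety of an $n$-dimensional variety \emph{nontrivial} if it is irreducible of dimension strictly between $0$ and $n$.

\begin{thmx}\label{C}
Let $(X,v)$ be an algebraic vector field of dimension $n\geq2$ with a zero $x_0$. The Lascar rank of its generic type is at most the maximal length $r$ of a chain
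$$\{x_0\}=V_r\subsetneq\dots\subsetneq V_0=X$$
of irreducible invariant subvarieties. Hence the generic type is minimal if no nontrivial invariant subvariety contains $x_0$, and $(X,v)$ is strongly minimal if and only if it has no nontrivial invariant subvariety.
\end{thmx}

The zero is needed: the classical example $x'=1$, $y'=xy+1$ has no invariant algebraic curve and is not minimal.

\subsection{Proof methods and organization of the paper}
Theorem \ref{C} is proved in Section 3, by specializing a family of invariant subvarieties to the zero. Sections 4 and 5 establish the following geometric statement. A zero is \emph{hyperbolic} if its eigenvalues are nonzero and the ratio of any two of them is not real.

\begin{thmx}\label{D}
Let $L$ be a line bundle on a smooth irreducible projective variety $X$ of dimension $n\geq2$, and let $W=H^0(X,\Theta_X\otimes L)$. Assume that
\begin{itemize}
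\item[(i)] $W$ generates the $1$-jets of $\Theta_X\otimes L$ at every point,
\item[(ii)] some nonzero $u\in W$ vanishes to order at least two at some point, with a leading term that is not a multiple of the radial vector field,
\item[(iii)] $M=L\otimes K_X^{-1}$ is ample.
\end{itemize}
Then every $v\in W$ outside a negligible set has only hyperbolic zeros and no nontrivial invariant subvariety.
\end{thmx}

The difficulty is that resonances may be dense among hyperbolic zeros, and they allow invariant germs of arbitrary multiplicity. But an invariant subvariety of minimal positive dimension has isolated singularities. We compute its degree by Bott's localization method \cite{Bot,BB}, in terms of equivariant multiplicities in the sense of Rossmann \cite{Ros}. The key point is that, off a real hypersurface, these multiplicities belong to a finite list. The Galois argument in Section 5 is in the spirit of Lunts \cite{Lun} and Coutinho--Pereira \cite{CP}. Theorems \ref{A} and \ref{B} are deduced in Section 6.

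\subsection{An open question}
We do not prove that the exceptional sets lie in \emph{complex} hypersurfaces. In particular, our real hypersurfaces may contain all the real vector fields.

\begin{question}
Do the strongly minimal vector fields contain a nonempty Zariski-open subset of $\Xi(n,d)$?
\end{question}

By Theorem \ref{C}, this is purely a question about invariant subvarieties over $\C$.

\section{Preliminaries}

\subsection{Invariant subvarieties}
A vector field on a possibly singular variety is a $\C$-derivation of its structure sheaf. A closed subvariety is \emph{invariant} if its ideal is stable, and a \emph{zero} is an invariant point. For a \emph{twisted} vector field, that is, a section of $\Theta_X\otimes L$, we apply these definitions in local trivializations of $L$.

\begin{fact}[Seidenberg \cite{Sei66,Sei67}]\label{seidenberg}
The minimal primes over an invariant ideal are invariant. A vector field on an irreducible variety leaves the singular locus invariant and lifts to the normalization.
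\end{fact}

\begin{fact}[Hrushovski--Sokolovi\'c; see {\cite[\S1.4 and \S5.4]{Jao23}}]\label{trivial}
A family of complex algebraic vector fields of dimension $n\geq2$ that satisfies (1) also satisfies (2).
\end{fact}

Negligible sets are stable under finite unions and under preimages by linear surjections. A semialgebraic set with empty interior is negligible. A point is \emph{generic} if it is generic over a fixed countable algebraically closed field $k_0\subset\C$ over which all the data are defined.

In our families, the vector fields having a nontrivial invariant subvariety of degree at most a given number form a constructible set. A Zariski-dense constructible set contains generic points. This gives:

\begin{lemma}\label{bounded}
If the generic members of the family have no nontrivial invariant subvariety, then for each $B$ the members having one of degree at most $B$ form a negligible set.
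\end{lemma}

\subsection{Formal structure of a zero}
Let $v$ be a formal vector field on $\C^n$ vanishing at $0$, with linear part $A$. Put $R=\C[[x_1,\dots,x_n]]$, with maximal ideal $\mathfrak m$.

\begin{lemma}\label{torus}
Assume $A=\mathrm{diag}(\lambda_1,\dots,\lambda_n)$. Let $T\subset(\C^*)^n$ be the torus defined by $t^a=1$ for all $a\in\mathbb Z^n$ with $a\cdot\lambda=0$. After a formal change of coordinates tangent to the identity, every invariant ideal of $R$ is stable under $T$. The Lie algebra $\mathfrak t$ of $T$ contains $\lambda$ and $\bar\lambda$.
\end{lemma}

\begin{proof}
In Poincar\'e--Dulac normal form, $\sum\lambda_ix_i\partial_i$ is the semisimple part of $v$ on each $R/\mathfrak m^j$, and its eigenspaces are the weight spaces of $T$. So $T$ preserves $\mathfrak a+\mathfrak m^j$ for every invariant ideal $\mathfrak a$ and every $j$. Finally, $\mathfrak t$ is defined by real equations.
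\end{proof}

If the $\lambda_i$ are $\Q$-linearly independent, the normal form is linear and all invariant ideals are monomial.

Now let $A$ be arbitrary. Suppose that $Aa_1=\lambda_1a_1$ with $a_1\neq0$, $\lambda_1\neq0$, and that no $j\lambda_1$ with $j\geq2$ is an eigenvalue. The equation $\lambda_1z\gamma'(z)=v(\gamma(z))$ has a unique solution $\gamma=\sum_{j\geq1}a_jz^j$, called a \emph{separatrix}. It is given by a recursion
\begin{equation}\label{recursion}
(j\lambda_1-A)a_j=\text{a polynomial in $a_1,\dots,a_{j-1}$ and the coefficients of $v$}.
\end{equation}

\begin{lemma}\label{branches}
Assume that the zero is hyperbolic. Let $\kappa\supset\C$ be a field and let $0\neq y\in(\tau\kappa[[\tau]])^n$ satisfy $v(y)=h\,dy/d\tau$ with $h\in\kappa((\tau))$. Then $y$ factors through one of the $n$ separatrices.
\end{lemma}

\begin{proof}
Let $l$ be the order of $y$. Comparing lowest terms gives $h=\rho\tau+\cdots$, and shows that the leading coefficient of $y$ is an eigenvector with eigenvalue $l\rho$, say $l\rho=\lambda_1$. Choose eigencoordinates in which the corresponding separatrix is the first axis. Then $\tilde y=(y_2,\dots,y_n)$ satisfies
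$$h\,d\tilde y/d\tau=\bigl(\mathrm{diag}(\lambda_2,\dots,\lambda_n)+O(\tau)\bigr)\tilde y.$$
If $\tilde y$ had finite order $l'$, some $\lambda_j/\lambda_1$ with $j\geq2$ would equal $l'/l$. So $\tilde y=0$.
\end{proof}

\section{A minimality criterion without non-resonance}

\subsection{Specialization at a zero}

\begin{lemma}\label{specialization}
Let $(X,v)$ and $(Y,w)$ be irreducible varieties with vector fields, $Y$ possibly singular, with zeros $x_0$ and $y_0$. Let $\sigma:Y\to X$ be a morphism with $\sigma(y_0)=x_0$, and let
$$\mathrm{graph}(\sigma)\subset Z_r\subset\dots\subset Z_0\subset Y\times X$$
with the $Z_i$ irreducible and invariant. Then there are irreducible invariant subvarieties $V_r\subset\dots\subset V_0$ of $X$ containing $x_0$, with $\dim V_i=\dim Z_i-\dim Y$.
\end{lemma}

\begin{proof}
We use induction on $\dim Y$, the case of a point being clear. Let $Y'\to Y$ be the normalized blow-up of $y_0$. The vector field lifts to $Y'$, because the ideal of $y_0$ is invariant and by Fact \ref{seidenberg}. The exceptional Cartier divisor $\mathcal E$ and its components are invariant. Choose a component $E$.

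There is a finite morphism $E\to\P(T_{y_0}Y)$, compatible with the vector field induced by the linear part of $w$. Its image is stable under the corresponding one-parameter linear group, hence under the Zariski closure of that group. By Borel's theorem the image contains a fixed point. The finitely many points of $E$ above it are invariant. So $E$ has a zero.

The strict transforms $Z_i'\subset Y'\times X$ are nested, irreducible and invariant, and they contain $E\times\{x_0\}$. Each $Z_i'\cap(\mathcal E\times X)$ is invariant, of pure dimension $\dim Z_i-1$. Starting from $i=r$, choose components $Z_i''$ of these intersections such that
$$E\times\{x_0\}\subset Z_r''\subset\dots\subset Z_0''.$$
The image of $Z_i''$ in $\mathcal E$ is irreducible and contains $E$, so $Z_i''\subset E\times X$. Apply the induction hypothesis to $E$ and the constant map $x_0$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
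We may take $X$ affine. Suppose that the generic type has Lascar rank $r$. Then there are a generic solution $a$ and algebraically closed differential fields $\C=F_0\subset\dots\subset F_r$ such that the loci $C_i$ of $a$ over $F_i$ have strictly decreasing dimensions. Over an algebraically closed differential field $F\supset F_r(a)$ we have
$$a\in C_r\subsetneq\dots\subsetneq C_0=X_F.$$
Each $C_i$ is irreducible, and over any differential extension of $F$ it has a generic point which is a solution.

For each $i$, choose solutions $b_{i1},\dots,b_{im}$ generic in $C_i$, all of them independent over $F$. Put $b=(a,(b_{ij}))$. For $m$ large, every $C_i$ is defined over $\C(b)$. Indeed, $C_i$ is cut out by polynomials of some degree at most $e$. If $m$ exceeds the dimension of the space of such polynomials, then one of them vanishes on $C_i$ exactly when it vanishes at $b_{i1},\dots,b_{im}$.

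Let $Y$ be the locus of $b$ over $\C$. It is invariant under the product vector field. The locus of $b$ over $F$ is $\{a\}\times\prod C_i^m$, which contains $(a,\dots,a)$. Since $a$ is generic in $X$, the variety $Y$ contains the diagonal, and hence the zero $y_0=(x_0,\dots,x_0)$. Let $\sigma:Y\to X$ be the first projection.

Let $c_i$ be a solution generic in $C_i$ over $F(b)$, and let $Z_i\subset Y\times X$ be the locus of $(b,c_i)$ over $\C$. It is irreducible and invariant, and its fiber over $b$ is $C_i$. So the $Z_i$ are nested and contain the graph of $\sigma$. Lemma \ref{specialization} gives invariant subvarieties through $x_0$ with $\dim V_i=\dim C_i$. This proves the bound.

If there is no nontrivial invariant subvariety, every solution is either a complex point or generic, and the generic type is minimal. This is (1). Conversely, the generic point of a nontrivial invariant subvariety is a solution violating (1) for $F=\C$. \qed

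\section{The degree of an invariant subvariety}

Let $X$ be smooth and projective, $v\in H^0(X,\Theta_X\otimes L)$ and $M=L\otimes K_X^{-1}$. Assume that the linear part of $v$ at every zero is invertible and diagonalizable. Let $Z$ be an irreducible invariant subvariety of dimension $k\geq1$.

\subsection{A localization formula}
At a zero $p$, trivialize $L$ and choose coordinates in which the linear part is $\sum\lambda_ix_i\partial_i$. For $I\subset\{1,\dots,n\}$, write $\lambda_I=\prod_{i\in I}\lambda_i$, and let $\C^I$ be the corresponding coordinate subspace. Let $J\subset\C[x]$ be the ideal of the tangent cone of $Z$ at $p$. Choose a monomial initial ideal $J_0$ of $J$; it is a flat limit of $J$ under a diagonal one-parameter group. Writing its $k$-cycle as $\sum_{|I|=k}m_I[\C^I]$, put
$$e_p(Z)=\sum_I\frac{m_I}{\lambda_I}.$$
This is zero if $p\notin Z$.

\begin{proposition}\label{localization}
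We have
$$M^k\cdot Z=\sum_{v(p)=0}(\lambda_{p,1}+\dots+\lambda_{p,n})^k\,e_p(Z).$$
In particular, if $M$ is ample then $Z$ contains a zero.
\end{proposition}

\begin{proof}
Local coordinates and a frame $\ell$ of $L$ give a frame $m=\ell\otimes(dx_1\wedge\dots\wedge dx_n)^{-1}$ of $M$. Choose a Hermitian metric on $M$ with $|m|=1$ near each zero. Write $v=v_\ell\otimes\ell$. The expressions
$$\mu=\bigl(\dv v_\ell+v_\ell(\log|m|^2)\bigr)\ell,\qquad \Omega=\db\partial\log|m|^2$$
do not depend on the coordinates or on $\ell$. The form $\frac i{2\pi}\Omega$ represents $c_1(M)$. The operator $d_v=\db+i_v$ has square zero, and $d_v(\mu+\Omega)=0$.

Off the zeros, choose an $L^{-1}$-valued $(1,0)$-form $\beta$ with $\beta(v)=1$. Then $d_v\beta=1+\db\beta$, so
$$(\mu+\Omega)^k=d_v\bigl(\beta(1+\db\beta)^{-1}(\mu+\Omega)^k\bigr).$$
Since $v$ is tangent to $Z$, we can restrict this identity to the smooth part of $Z$. In bidegree $(k,k)$ it gives $\Omega^k=\db\eta$, where
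$$\eta=\beta\wedge\sum_{j=1}^k\binom kj\mu^j(-\db\beta)^{j-1}\wedge\Omega^{k-j}.$$
Let $\chi$ be a cut-off function equal to $1$ near the zeros and supported where $|m|=1$. The current $[Z]$ is closed, so
\begin{equation}\label{stokes}
\int_Z\Omega^k=\int_Z(\dv v)^k\;\db\chi\wedge\beta\wedge(-\db\beta)^{k-1}.
\end{equation}

Near each zero, pass to the coordinates $x/\varepsilon$. In these coordinates take for $\chi$ a fixed radial function, and take $\beta=\sum\bar v_i\,dx_i/\sum|v_i|^2$. As $\varepsilon\to0$, the vector field tends to its linear part, and $\beta$ tends to $\beta_0=\sum\overline{\lambda_ix_i}\,dx_i/\sum|\lambda_ix_i|^2$ on the support of $d\chi$. Integration currents vary continuously in flat families \cite{Kin}, so $[Z]$ tends to the cycle $C_p$ of the tangent cone. Thus \eqref{stokes} equals
$$\sum_p\Bigl(\sum_i\lambda_{p,i}\Bigr)^k\int_{C_p}\db\chi\wedge\beta_0\wedge(-\db\beta_0)^{k-1}.$$
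This holds for every choice of eigencoordinates. So we may replace $C_p$ by any translate under the diagonal torus and then, in the limit, by $\sum m_I[\C^I]$. On $\C^I$, the substitution $u_i=\lambda_ix_i$ and the Bochner--Martinelli formula show that the integral is $(-2\pi i)^k/\lambda_I$. Multiplying by $(i/2\pi)^k$ gives the result.
\end{proof}

\subsection{Tame zeros}
For $1\leq k\leq n$, let $\Sigma$ be a set of pairs $(I,i)$ with $|I|=k$ and $i\in I$. Call $\Sigma$ \emph{saturated} if $(I,i)\in\Sigma$ implies $(I,j)\in\Sigma$ for all $j\in I$. Consider the rational function of $2n$ variables
$$\Psi_\Sigma(\mu,s)=\sum_{(I,i)\in\Sigma}\frac1{\mu_I\prod_{j\in I\setminus\{i\}}(s_i-s_j)}.$$

\begin{definition}
A zero is \emph{tame} if it is hyperbolic and its eigenvalues satisfy $\Psi_\Sigma(\bar\lambda,s)\neq0$ for every non-saturated $\Sigma$, where $s_i=-\lambda_i/\bar\lambda_i$.
\end{definition}

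Hyperbolicity says that the $s_i$ are defined and distinct. Tameness is unaffected by permuting the eigenvalues or multiplying them by a common scalar.

\begin{lemma}\label{tame}
The spectra $\lambda\in\C^n$ that are not tame form a negligible set.
\end{lemma}

\begin{proof}
Suppose $(I,i)\in\Sigma$ and $(I,j)\notin\Sigma$, with $j\in I$. The coefficient of $1/\mu_I$ in $\Psi_\Sigma$ has a pole along $s_i=s_j$. The monomials $1/\mu_I$ are linearly independent over $\C(s)$, so $\Psi_\Sigma\neq0$. Hence $\Psi_\Sigma(\bar\lambda,s)$ is a nonzero rational function of $(\lambda,\bar\lambda)$. There are finitely many $\Sigma$.
\end{proof}

\begin{proposition}\label{multiplicity}
Let $p$ be a tame zero at which $Z$ is smooth or has an isolated singularity. Then there is a set $\mathcal P$ of $k$-element subsets of $\{1,\dots,n\}$ such that
$$e_p(Z)=\sum_{I\in\mathcal P}\frac1{\lambda_I}.$$
\end{proposition}

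\begin{proof}
Use the coordinates and the torus $T$ of Lemma \ref{torus}. Let $\mathfrak a\subset R$ be the ideal of $Z$, and define
$$\mathcal K(t)=\sum_j(-1)^j\,\mathrm{tr}\bigl(t\mid\Tor_j^R(R/\mathfrak a,\C)\bigr),\qquad t\in T.$$

\begin{claim}
For $\xi\in\mathfrak t$ we have $\mathcal K(e^{-\xi})=P(\xi)+O(|\xi|^{n-k+1})$, where $P(\xi)=\sum_Im_I\prod_{j\notin I}\xi_j$.
\end{claim}

\begin{proof}[Proof of the claim]
Following Serre, filter the Koszul complex of $R/\mathfrak a$ by total degree. The associated graded complex is the Koszul complex of $\C[x]/J$, which is exact in high degrees. By completeness, a deep enough step of the filtration is exact. So $R/\mathfrak a$ and $\C[x]/J$ have the same function $\mathcal K$.

For a graded module, $\mathcal K$ is determined by the Hilbert series for $T\times\C^*$. This series is the same for $J$ and $J_0$. Finally, $\C[x]/J_0$ has a filtration whose factors are shifted coordinate rings of subspaces $\C^I$ with $|I|\leq k$. Those with $|I|=k$ occur $m_I$ times, and each factor contributes a monomial times $\prod_{j\notin I}(1-t_j)$.
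\end{proof}

Let $S$ be the set of indices $i$ such that the formal germ of $Z$ contains the $i$-th axis.

\begin{claim}
If $i\notin S$, then $P$ vanishes on $\mathfrak t\cap\{\xi_i=0\}$. If $i\in S$, there is a $k$-element set $I_i\ni i$ such that $P=\prod_{j\notin I_i}\xi_j$ on this subspace.
\end{claim}

\begin{proof}[Proof of the claim]
A $T$-stable submodule of a finite free $R$-module is closed, so it is generated by weight vectors. Hence $R/\mathfrak a$ has a finite free resolution $F_\bullet$ with bases of weight vectors. The function $\mathcal K$ is the alternating sum of their weights.

Let $\mathfrak q=(x_j:j\neq i)$, with residue field $\kappa=\C((x_i))$. An element $t\in T$ with $t_i=1$ acts trivially on $\kappa$. Computing its trace on $F_\bullet\otimes\kappa$ gives
$$\mathcal K(t)=\sum_j(-1)^j\,\mathrm{tr}_\kappa\bigl(t\mid\Tor_j^{R_\mathfrak q}((R/\mathfrak a)_\mathfrak q,\kappa)\bigr).$$
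This is zero if $i\notin S$. If $i\in S$, then $(R/\mathfrak a)_\mathfrak q$ is regular of codimension $n-k$, because the singularity is isolated. So $\mathfrak a\otimes\kappa$ is an $(n-k)$-dimensional subspace of $\mathfrak q\otimes\kappa$, and the Tor groups are its exterior powers. The weights of $\mathfrak q\otimes\kappa$ are the $t_j$ with $j\neq i$. Thus, on the group $T\cap\{t_i=1\}$, we have $\mathcal K(t)=\prod_{j\notin I_i}(1-t_j)$ for some $k$-element set $I_i\ni i$. Now apply Claim 1.
\end{proof}

The line $\xi(z)=\lambda+z\bar\lambda$ lies in $\mathfrak t$, and $\xi_j(z)=\bar\lambda_j(z-s_j)$. Consider
$$e(z)=\sum_I\frac{m_I}{\xi_I(z)}=\frac{P(\xi(z))}{\xi_1(z)\cdots\xi_n(z)}.$$
It is $O(z^{-k})$ at infinity, and $e(0)=e_p(Z)$. The $s_j$ are distinct. By Claim 2, the poles of $e$ are the $s_i$ with $i\in S$. They are simple, with residues
$$\frac1{\bar\lambda_{I_i}\prod_{j\in I_i\setminus\{i\}}(s_i-s_j)}.$$
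Put $\Sigma=\{(I_i,i):i\in S\}$. If $k=1$, it is saturated. If $k\geq2$, the residues add up to zero, that is, $\Psi_\Sigma(\bar\lambda,s)=0$. So $\Sigma$ is saturated by tameness.

Let $\mathcal P$ be the set of the $I_i$. Then $e(z)$ and $\sum_{I\in\mathcal P}1/\xi_I(z)$ have the same principal parts and vanish at infinity. They are therefore equal. Set $z=0$.
\end{proof}

\section{Twisted vector fields without invariant subvarieties}

We work under the hypotheses of Theorem \ref{D}.

\subsection{The separatrices of a generic vector field}

\begin{lemma}\label{model}
Let $r\geq2$, and let $\theta\in\C$ be transcendental. The separatrix of
$$v_\theta=(x_1+x_2)\partial_1+(\theta x_2-x_1^r)\partial_2$$
with eigenvalue $1$ lies on no algebraic curve.
\end{lemma}

\begin{proof}
The separatrix is a graph $x_2=\varphi(x_1)=\sum_{j\geq2}b_jx_1^j$, with $(x_1+\varphi)\varphi'=\theta\varphi-x_1^r$. This means
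$$(\theta-j)\,b_j=\mathbf 1_{j=r}+\sum_{\substack{a+c=j+1\\a,c\geq2}}c\,b_ab_c.$$
View $b_j$ as an element of $\Q(\theta)$. By induction, $b_j=0$ unless $j\equiv1\pmod{r-1}$. In that case $b_j$ is regular and positive on the interval $(j,\infty)$, and it has a pole at $j$. So the $b_j$ lie in no finitely generated $\Q$-subalgebra of $\Q(\theta)$.

If $\varphi$ satisfied a polynomial equation over $\C$, it would satisfy one over $\Q(\theta)$, by linear algebra. By Eisenstein's theorem, its coefficients would then lie in such a subalgebra.
\end{proof}

\begin{proposition}\label{generic}
A generic $v\in W$ has no nontrivial invariant subvariety, and its eigenvalues at each zero are distinct and nonzero.
\end{proposition}

\begin{proof}
Let $u$ vanish to order $r\geq2$ at $p_0$ as in (ii). Its leading term $Q$ satisfies $Q(e)\notin\C e$ for some vector $e$. So on a Zariski neighborhood $U$ of $p_0$ we can trivialize $L$ and choose \'etale coordinates $x$, vanishing at $p_0$, in which $Q(e_1)=e_2$. We include these choices in the data defined over $k_0$.

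By (i), $\mathcal I=\{(v,p):v(p)=0\}$ is a vector bundle over $X$ with $\dim\mathcal I=\dim W$. It dominates $W$, since a nondegenerate zero persists. If $v$ is generic and $v(p)=0$, then $(v,p)$ is generic in $\mathcal I$. In particular $p\in U$. Taking the linear part is a surjection of vector bundles $\mathcal I|_U\to U\times\mathrm{Mat}_n$. So the eigenvalues at $p$ are algebraically independent over $k_0$. Moreover, the cover of $\mathcal I|_U$ that orders them is irreducible, because this is so for $\mathrm{Mat}_n$. Hence every permutation of the eigenvalues is induced by an automorphism of $\C$ fixing $k_0$, $v$ and $p$.

By Lemma \ref{torus}, the formal germ at $p$ of an invariant subvariety is a union of coordinate subspaces, and the axes are the separatrices $\gamma_1,\dots,\gamma_n$. Let $Z_1$ be the Zariski closure of $\gamma_1$. It is irreducible and invariant. Since $\gamma_1$ does not lie in the singular locus of $Z_1$, exactly one formal branch $\C^I$ of $Z_1$ contains $\gamma_1$. The set $I$ is then stable under all permutations fixing $1$. So $Z_1$ is either a curve or all of $X$.

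Suppose that $Z_1$ is a curve. Then for some $D$ the separatrix $\gamma_1$ has the following property:
\begin{itemize}
\item[$(*)$] a nonzero polynomial of degree at most $D$ in $x_1,x_2$ vanishes on it.
\end{itemize}
The tuples $(v,p,\lambda_1,a_1)$, with $a_1$ an eigenvector for $\lambda_1$, form an irreducible variety over $k_0$. By \eqref{recursion}, property $(*)$ is the vanishing of the maximal minors of a matrix whose entries are rational functions on this variety. These are regular wherever no $j\lambda_1$ with $j\geq2$ is an eigenvalue. So $(*)$ holds at all such points with $\lambda_1\neq0$, generic or not.

Choose $u_{ij}\in W$ with $u_{ij}=x_i\partial_j+O(|x|^2)$. Put $w=(3,4,\dots,4)$ and $h_\varepsilon(x)=(\varepsilon^{w_i}x_i)_i$. Pulling back by $h_\varepsilon$ multiplies $x^\alpha\partial_j$ by $\varepsilon^{w\cdot\alpha-w_j}$. This exponent is at most $1$ for linear terms, and at least $2$ for higher terms. Therefore, coefficientwise as $\varepsilon\to0$,
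$$\varepsilon^{w_j-w_i}h_\varepsilon^*u_{ij}\to x_i\partial_j,\qquad\varepsilon^{4-3r}h_\varepsilon^*u\to x_1^r\partial_2.$$
So there are $v_\varepsilon\in W$ such that $h_\varepsilon^*v_\varepsilon$ has the same linear part as $v_\theta$, regarded as a vector field on $\C^n$, and converges to $v_\theta$. Property $(*)$ for the eigenvalue $1$ is preserved by $h_\varepsilon$, and by \eqref{recursion} it passes to the limit. This contradicts Lemma \ref{model}.

Thus all separatrices of a generic $v$ are Zariski dense, and no nontrivial invariant subvariety contains a zero. Conclude by (iii) and Proposition \ref{localization}.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
Let $W^\circ$ be the set of $v\in W$ whose eigenvalues at each zero are distinct and nonzero. It is Zariski open because $X$ is proper, and nonempty by Proposition \ref{generic}. Choose a connected finite \'etale cover $\widetilde W\to W^\circ$ on which the zeros and their eigenvalues are labeled. For $1\leq k<n$ and any set $\mathcal P$ of pairs $(p,I)$ with $|I|=k$, the expression
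$$\Phi_{\mathcal P}=\sum_{(p,I)\in\mathcal P}\frac{(\lambda_{p,1}+\dots+\lambda_{p,n})^k}{\lambda_{p,I}}$$
is a regular function on $\widetilde W$. There are finitely many of these functions. Let $B$ bound the absolute values of those that are constant. Remove from $W^\circ$ the following three sets.
\begin{itemize}
\item The $v$ having a zero that is not tame. By (i), the spectrum at each zero is locally a submersive function of $v$. By Lemma \ref{tame}, this semialgebraic set has empty interior.
\item The $v$ above which some nonconstant $\Phi_{\mathcal P}$ takes a real value. This set is also semialgebraic with empty interior.
\item The $v$ having a nontrivial invariant subvariety of $M$-degree at most $B$. This set is negligible by Proposition \ref{generic} and Lemma \ref{bounded}.
\end{itemize}
Suppose that a remaining $v$ has a nontrivial invariant subvariety, and take one, $Z$, of minimal dimension $k$. Its singular locus is invariant, hence finite. By Propositions \ref{localization} and \ref{multiplicity}, the integer $M^k\cdot Z$ is the value of some $\Phi_{\mathcal P}$ above $v$. This function must be constant. Hence $M^k\cdot Z\leq B$, a contradiction. \qed

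\subsection{An effective range}
Let $X\subset\P^N$ be as in Theorem \ref{B}, with hyperplane class $H$. We use two classical results.

\begin{fact}[Mumford, see \cite{BM}; {\cite[Chapter 7]{BS}}]\label{classical}
The double point class $G=(\delta-n-2)H-K_X$ is base point free. If $\delta\geq2$, then $K_X+nH$ is nef.
\end{fact}

The bundle $E=\Omega_X^{n-1}(n)$ is globally generated, being a quotient of the restriction of $\Omega^{n-1}_{\P^N}(n)$. With $b=d-\delta+2$ and $L=\O_X(d)$, we have
\begin{equation}\label{positivity}
\Theta_X(d)=E\otimes\O_X(G+bH),\qquad M=G+(b+n)H.
\end{equation}

\begin{corollary}\label{effective}
Theorem \ref{D} applies to $L=\O_X(d)$ for all $d\geq\max(1,\delta-1)$.
\end{corollary}

\begin{proof}
Here $b\geq1$. So $M$ is ample, and $\Theta_X(d)$ is the tensor product of the globally generated bundle $E(G)$ with the very ample $\O_X(b)$. This gives (i) and (iii).

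Some nonzero section $f$ of $\O_X(b)$ vanishes to order at least two at a point $p$. If $\delta\geq2$, use a tangent hyperplane not containing $X$. If $\delta=1$, use $b\geq2$. Multiply $f$ by a section of $E(G)$ that is nonzero at $p$. The leading term of the product is a polynomial times a constant vector, which gives (ii).
\end{proof}

\section{Stable families of strongly minimal equations}

The \emph{trace} of a vector field at a zero is the trace of its linear part.

\subsection{The affine space}
A field $v=\sum f_i\partial_{y_i}\in\Xi(n,d)$ extends to a section $\bar v$ of $\Theta_{\P^n}(d-1)$. In the chart $z=1/y_1$, $u_j=y_j/y_1$, it reads
$$\bar v=-zg_1\partial_z+\sum_{j\geq2}(g_j-u_jg_1)\partial_{u_j},\qquad g_j=z^df_j(1/z,u/z).$$
The hyperplane at infinity $H_\infty$ is invariant. Restriction to it is a linear surjection $v\mapsto v_\infty$ onto $H^0(\Theta_{\P^{n-1}}(d-1))$.

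\begin{proposition}\label{affine}
Let $n,d\geq2$. Every $v\in\Xi(n,d)$ outside a negligible set satisfies:
\begin{itemize}
\item[(a)] $v$ has $d^n$ simple zeros, which span $\A^n$ and have distinct traces,
\item[(b)] all zeros of $\bar v$ on $\P^n$ are hyperbolic,
\item[(c)] $v$ has no nontrivial invariant subvariety in $\A^n$.
\end{itemize}
\end{proposition}

\begin{proof}
Condition (a) is constructible. It holds in a Euclidean neighborhood of $\sum c_iP(y_i)\partial_{y_i}$, for a general polynomial $P$ of degree $d$ and general constants $c_i$. So it holds on a nonempty Zariski-open set. The linear part at a simple zero can be varied freely, so the zeros in $\A^n$ are hyperbolic off a negligible set.

Off a negligible set, $v_\infty$ has hyperbolic zeros and no nontrivial invariant subvariety. For $n\geq3$ this is Corollary \ref{effective}, and for $n=2$ it only asks for simple zeros. At a zero $p$ of $v_\infty$, the field $\bar v$ has one further eigenvalue, namely $-g_1(p)$. Let $g$ be a form of degree $d-1$ vanishing at no zero of $v_\infty$. Adding $tg\sum y_i\partial_{y_i}$ to $v$ does not change $v_\infty$, and it shifts this eigenvalue by $-tg(p)$. So (b) holds for $t$ outside finitely many real lines. The semialgebraic set where (b) fails thus has empty interior.

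Now let $Z\subset\A^n$ be nontrivial and invariant. Then $\overline Z\cap H_\infty$ is invariant of dimension $\dim Z-1$, so $Z$ is a curve. Its branches at infinity are not contained in the invariant hyperplane $H_\infty$, so they are centered at zeros of $\bar v$. By Lemma \ref{branches}, each of them is the unique separatrix transverse to $H_\infty$ at its center. Hence $\deg Z$ is at most the number $1+d+\dots+d^{n-1}$ of zeros of $v_\infty$.

A generic $v\in\Xi(n,d)$ has no nontrivial invariant subvariety in $\A^n$, by Coutinho \cite[Theorem 4.3]{Cou}; see \cite[\S5.2]{Jao23}. Lemma \ref{bounded} now gives (c).
\end{proof}

By Theorem \ref{C} and Fact \ref{trivial}, this proves (1) and (2) in Theorem \ref{A}.

\subsection{Complements of hyperplane sections}

\begin{proposition}\label{projective}
Let $d\geq\max(1,\delta-1)$. Every $v\in\Xi(X_0,d)$ outside a negligible set satisfies:
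\begin{itemize}
\item[(a)] the twisted field has zeros, they all lie in $X_0$, and the traces of $v$ at them are distinct,
\item[(b)] all these zeros are hyperbolic,
\item[(c)] there is no nontrivial invariant subvariety in $X$.
\end{itemize}
\end{proposition}

\begin{proof}
Corollary \ref{effective} gives (b) and (c). Proposition \ref{localization} for $Z=X$ gives a zero. The pairs $(v,p)\in\mathcal I$ with $p\in H_X$ form a set of pure dimension $\dim W-1$, so a general $v$ has no zero on $H_X$.

By \eqref{positivity}, the values of $v$ at two distinct points can be prescribed independently. So the pairs with a second zero on $H_X$ form a set of dimension at most $\dim W-2$. Hence some twisted field $v_0$ has exactly one zero $p$ on $H_X$, and this zero is nondegenerate with nonzero trace. Let $v$ tend to $v_0$, with its zero near $p$ lying in $X_0$. The trace of $v|_{X_0}$ at this zero tends to infinity, while the other traces remain bounded.

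So the constructible set of pairs $(v,p)$ whose trace is shared with another zero misses a nonempty Euclidean open subset of the irreducible variety $\mathcal I$. It therefore has dimension less than $\dim W$, which gives (a).
\end{proof}

This proves (1) and (2) in Theorem \ref{B}.

\begin{proof}[Proof of the optimality in Theorem \ref{B}]
If $\delta=1$ and $d=0$, the fields are linear fields on $\P^n$, and a general one has $n+1$ invariant hyperplanes.

If $\delta\geq2$, take a smooth hypersurface $X=\{F=0\}\subset\P^{n+1}$ with $n\geq3$ odd, and take $d=\delta-2$. Since $H^1(\O_X(d))=0$, a section of $\Theta_X(d)$ comes from a homogeneous field $\sum G_i\partial_i$ of degree $\delta-1$. After subtracting a multiple of the Euler field, we have $\sum G_i\partial_iF=0$. The partial derivatives of $F$ form a regular sequence, so $G_i=\sum_ja_{ij}\partial_jF$ with $(a_{ij})$ constant and skew-symmetric. This matrix has odd size, so the field kills a nonzero linear form. For a general matrix, this form cuts out a nonempty invariant hypersurface in $X_0$. Thus (1) fails on a nonempty Zariski-open set.
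\end{proof}

\subsection{Relations between two solutions}
We treat both families together, with $(X,X_0)=(\P^n,\A^n)$ in the affine case. Let $v$ and $w$ satisfy the conclusions of Proposition \ref{affine} or \ref{projective}. By (2), to prove (3) it suffices to consider nonconstant solutions $x$ of $v$ and $y$ of $w$ with $\trdeg(\C(x,y)/\C)=n$. By (1), both are generic points of $X$, and $\K=\C(x,y)$ is finite over both $\C(x)$ and $\C(y)$.

We write $\bar v,\bar w$ for local representatives of the twisted fields. Contracting a local volume form with $\bar v$ gives an $(n-1)$-form $\omega_v$. These forms generate a subsheaf of $\Omega_X^{n-1}$ isomorphic to $M^{-1}$.

\begin{lemma}\label{valuation}
Let $\nu$ be a valuation of $\K$ whose center via $x$ is a non-invariant prime divisor $Q\subset X$.
\begin{itemize}
\item[(i)] Its center via $y$ is a non-invariant prime divisor $Q'\subset X$.
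\item[(ii)] If $Q$ and $Q'$ both meet $X_0$, then $\nu$ is unramified over $\C(x)$ and over $\C(y)$.
\item[(iii)] The pullbacks to $\K$ of $\omega_v$ at $Q$ and of $\omega_w$ at $Q'$ differ by a $\nu$-unit.
\end{itemize}
\end{lemma}

\begin{proof}
Since $Q$ is not invariant, Taylor expansion along $\bar v$ identifies $\widehat\O_{X,Q}$ with $\C(Q)[[t]]$, and $\bar v$ with $d/dt$. Let $\kappa$ be the algebraic closure of $\C(Q)$. By Puiseux's theorem, $\nu$ is induced by an embedding $\K\subset\kappa((\tau))$, where $\tau$ is a root of $t$. The derivation of $\K$ is then a multiple of $d/d\tau$. So $y(\tau)\in X(\kappa[[\tau]])$ satisfies $\bar w(y)=h\,dy/d\tau$ for some $h\neq0$.

The residue field of $\nu$ on $\C(y)$ has transcendence degree $n-1\geq1$. If $y(0)$ were a zero of $\bar w$, then $y(\tau)$ would factor through a separatrix defined over $\C$, by Lemma \ref{branches}. That residue field would then be $\C$. So $y(0)$ is not a zero, and $y(\tau)$ is the formal integral curve of $\bar w$ through $y(0)$, evaluated at $\sigma=\int_0^\tau d\tau/h$.

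The residue field is therefore $\C(y(0))$, and $y(0)$ is the generic point of a divisor $Q'$. This divisor is not invariant, because $y(\tau)$ does not lie in it. Thus (i) holds, and $\widehat\O_{X,Q'}=\C(Q')[[\sigma]]$ with $\bar w=d/d\sigma$.

In the situation of (ii), take $\bar v=v$ and $\bar w=w$. Then $\sigma=t$, so $\K\subset\kappa((t))$, and $t$ is a uniformizer at both $Q$ and $Q'$.

For (iii), each of the two forms is a unit times $du_1\wedge\dots\wedge du_{n-1}$, for some transcendence basis $u$ of $\kappa$ over $\C$. Two such products differ by an element of $\kappa^*$.
\end{proof}

\begin{proof}[Proof of (3) in Theorem \ref{A}]
No divisor in $\A^n$ is invariant, while $H_\infty$ is. By Lemma \ref{valuation}, the normalization of $\A^n$ in $\K$ via $x$ is unramified in codimension one, and $y$ is regular on it. By purity of the branch locus and simple connectedness of $\A^n$, this normalization is $\A^n$ itself. Thus $y=\phi(x)$ for a dominant polynomial map $\phi$, of some degree $m\geq1$, with $d\phi(v)=w\circ\phi$.

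The top-degree part of $w$ has no nontrivial zero, since this would give a zero at infinity with a vanishing eigenvalue. So $w\circ\phi$ has degree $dm$, while $d\phi(v)$ has degree at most $m+d-1$. Hence $m=1$. If $w=v$, then $\phi$ permutes the zeros and preserves their traces. By (a) it is the identity.
\end{proof}

In the projective case we will count coincidences. Put $P=M/(b+n)$. By \eqref{positivity}, $P-H$ is nef.

\begin{lemma}\label{count}
The number $N_0=c_n(\Theta_X(d))$ of zeros satisfies $N_0>(n+1)P^n$.
\end{lemma}

\begin{proof}
Put $D=G+bH$. Then $N_0=\sum_jc_j(E)D^{n-j}$, and all terms are nonnegative. If $b\geq2$, then $D-2P$ is nef, so $N_0\geq2^nP^n>(n+1)P^n$.

If $b=1$, then $\delta\geq2$, $M=(n+1)P$ and $D-P=\frac n{n+1}G$. Since $c_1(E)=(n-1)K_X+n^2H$, the first two terms give
$$N_0\geq\bigl(M+(n-1)(K_X+nH)\bigr)D^{n-1}.$$
By Fact \ref{classical}, this is at least $(n+1)P^n$. The inequality is strict unless $G\cdot H^{n-1}$ and $(K_X+nH)H^{n-1}$ both vanish. Their sum is $\delta(\delta-2)$, so only the quadric with $d=1$ remains. There $P^n=2$, and
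$$c(\Theta_X(1))=\frac{(1+2H)^{n+2}}{(1+H)(1+3H)}$$
gives $N_0=2\lfloor(2^{n+2}-1)/3\rfloor>2(n+1)$.
\end{proof}

\begin{proof}[Proof of (3) in Theorem \ref{B}]
Let $\pi_1:\Gamma\to X$ and $\pi_2:\Gamma'\to X$ be the normalizations of $X$ in $\K$, via $x$ and via $y$. No divisor of $X$ is invariant. By Lemma \ref{valuation}(i) and symmetry, the prime divisors of $\Gamma$ and $\Gamma'$ define the same valuations. By (iii), the section rings of the ample bundles $\pi_1^*M$ and $\pi_2^*M$ coincide. Hence $\Gamma=\Gamma'$ and $\pi_1^*M\simeq\pi_2^*M$. Let $e$ be the degree of $\pi_1$.

Let $p$ be a zero of $v$, let $z\in\pi_1^{-1}(p)$, and put $q=\pi_2(z)$. Write $\bar w=gw$ near $q$. The field $gv+\bar w$ is regular near $(p,q)$ in $X\times X$. It is tangent to the image of $\Gamma$ and to $\{p\}\times X$, whose intersection is finite. So $(p,q)$ is a zero of this field. Thus $q$ is a zero of $\bar w$, and $q\in X_0$. By Lemma \ref{valuation}(ii) and purity, $\pi_1$ and $\pi_2$ are \'etale at $z$. In particular $v$ at $p$ and $w$ at $q$ have the same trace.

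Suppose first that $w=v$ and $x\neq y$. Then $q=p$ by (a), so $\pi_1$ and $\pi_2$ agree at the $eN_0$ points above the zeros. These points are isolated in $\{\pi_1=\pi_2\}$. Indeed, this locus is invariant near them, so a component of positive dimension would project onto a nontrivial invariant subvariety of $X$.

Choose a finite linear projection $\rho:X\to\P^n$ that is \'etale at the zeros. The same points are isolated in the preimage of the diagonal under $(\rho\pi_1,\rho\pi_2)$. The diagonal is the zero locus of a section of the globally generated bundle $\O(1)\boxtimes\Theta_{\P^n}(-1)$. Isolated zeros persist when this section is perturbed to a general one, so their number is at most the top Chern number on $\Gamma$. Since $P-H$ is nef and $\pi_1^*P=\pi_2^*P$, we obtain
$$eN_0\leq\sum_{i=0}^n(\pi_1^*H)^i(\pi_2^*H)^{n-i}\leq(n+1)\,e\,P^n.$$
This contradicts Lemma \ref{count}. So distinct nonconstant solutions of the same field are independent.

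Return to arbitrary $v$ and $w$. Every conjugate of $y$ over $\C(x)$ is a nonconstant solution of $w$ that is algebraic over $\C(y)$. By what we have just shown, it equals $y$. Hence $\K=\C(x)$, and by symmetry $\K=\C(y)$. So $\pi_1$ and $\pi_2$ are isomorphisms, and $\phi=\pi_2\pi_1^{-1}$ is an automorphism of $X$ carrying $x$ to $y$ and $v$ to $w$. It preserves $X_0$, which is the complement of the poles of both fields. If $v=w$, then $y=x$ and $\phi$ is the identity.
\end{proof}

\begin{thebibliography}{DEJ25}

\bibitem[BB72]{BB} P. Baum and R. Bott. Singularities of holomorphic foliations. \emph{J. Differential Geom.} 7 (1972), 279--342.

\bibitem[BM93]{BM} D. Bayer and D. Mumford. What can be computed in algebraic geometry? In \emph{Computational algebraic geometry and commutative algebra (Cortona, 1991)}, Cambridge Univ. Press, 1993, 1--48.

\bibitem[Bot67]{Bot} R. Bott. Vector fields and characteristic numbers. \emph{Michigan Math. J.} 14 (1967), 231--244.

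\bibitem[BS95]{BS} M. Beltrametti and A. Sommese. \emph{The adjunction theory of complex projective varieties}. De Gruyter, 1995.

\bibitem[Cou11]{Cou} S. C. Coutinho. Foliations of multiprojective spaces and a conjecture of Bernstein and Lunts. \emph{Trans. Amer. Math. Soc.} 363 (2011), 2125--2142.

\bibitem[CP06]{CP} S. C. Coutinho and J. V. Pereira. On the density of algebraic foliations without algebraic invariant sets. \emph{J. Reine Angew. Math.} 594 (2006), 117--135.

\bibitem[DEJ25]{DEJ} Y. Duan, C. Eagles and L. Jimenez. Algebraic independence of solutions to multiple Lotka--Volterra systems. arXiv:2507.17090.

\bibitem[DF23]{DF} M. DeVilbiss and J. Freitag. Generic differential equations are strongly minimal. \emph{Compos. Math.} 159 (2023), 1387--1412.

\bibitem[Jao21]{Jao21} R. Jaoui. Generic planar algebraic vector fields are strongly minimal and disintegrated. \emph{Algebra Number Theory} 15 (2021), 2449--2483.

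\bibitem[Jao23]{Jao23} R. Jaoui. On the density of strongly minimal algebraic vector fields. arXiv:2301.06362.

\bibitem[Kin71]{Kin} J. King. The currents defined by analytic varieties. \emph{Acta Math.} 127 (1971), 185--220.

\bibitem[Lin88]{Lin} A. Lins Neto. Algebraic solutions of polynomial differential equations and foliations in dimension two. In \emph{Holomorphic dynamics (Mexico, 1986)}, Lecture Notes in Math. 1345, Springer, 1988, 192--232.

\bibitem[LR03]{LR} F. Loray and J. Rebelo. Minimal, rigid foliations by curves on $\C\P^n$. \emph{J. Eur. Math. Soc.} 5 (2003), 147--201.

\bibitem[LS96]{LS} A. Lins Neto and M. Soares. Algebraic solutions of one-dimensional foliations. \emph{J. Differential Geom.} 43 (1996), 652--673.

\bibitem[Lun89]{Lun} V. Lunts. Algebraic varieties preserved by generic flows. \emph{Duke Math. J.} 58 (1989), 531--554.

\bibitem[Ros89]{Ros} W. Rossmann. Equivariant multiplicities on complex varieties. \emph{Ast\'erisque} 173--174 (1989), 313--330.

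\bibitem[Sei66]{Sei66} A. Seidenberg. Derivations and integral closure. \emph{Pacific J. Math.} 16 (1966), 167--173.

\bibitem[Sei67]{Sei67} A. Seidenberg. Differential ideals in rings of finitely generated type. \emph{Amer. J. Math.} 89 (1967), 22--42.

\bibitem[Soa93]{Soa} M. Soares. On algebraic sets invariant by one-dimensional foliations on $\C P(3)$. \emph{Ann. Inst. Fourier} 43 (1993), 143--162.

\end{thebibliography}

\end{document}
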